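\documentclass[english]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\newcommand\C{{\mathbb C}}
\newcommand\Q{{\mathbb Q}}
\newcommand\R{{\mathbb R}}
\newcommand\A{{\mathbb A}}
\newcommand\p{{\mathbb P}}
\newcommand\kk{{\mathrm k}}
\newcommand\Cr{{\mathrm{Cr}}}
\newcommand\Aut{{\mathrm{Aut}}}
\newcommand\Der{{\mathrm{Der}}}
\newcommand\id{{\mathrm{id}}}
\newcommand\lcr{{\mathfrak{cr}}}
\newcommand\VF{{\mathfrak X}}
\newcommand\w{{\mathfrak w}}
\newcommand\h{{\mathfrak h}}
\newcommand\OO{{\mathcal O}}
\newcommand\cA{{\mathcal A}}
\newcommand\cC{{\mathcal C}}
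\newcommand\cH{{\mathcal H}}
\newcommand\cN{{\mathcal N}}
\newcommand\cW{{\mathcal W}}
\newcommand\cX{{\mathcal X}}

\title{The Lie algebras of the Cremona groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14E07, 17B66, 14E30}

\begin{document}

\begin{abstract}
We solve Mumford's problem of attaching to the Cremona group a Lie algebra of vector fields tangent to families of Cremona transformations. In the plane, it consists of the rational vector fields whose polar curves can be transformed into lines.

In every dimension $n\ge 2$, we show that the tangent cone of the Cremona group at the identity is a simple Lie algebra, we describe it by its poles, and we prove that its automorphism group is the Cremona group. It is generated by the Lie algebras of the algebraic subgroups if and only if $n=2$.
\end{abstract}

\maketitle

\section{Introduction}

In 1974, D.~Mumford \cite{Mum} proposed a problem in two parts on the plane Cremona group. The first part is to give the group a topology. The second is to attach to it a Lie algebra, made of the meromorphic vector fields on $\p^2$ that ``integrate'' into an analytic family of Cremona transformations.\\

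Let $\Cr_n(\C)$ be the group of birational transformations of $\p^n_\C$, where $n\ge 2$. The first part of the problem was solved by J.~Blanc and J.-P.~Furter \cite{BF}, who constructed a Euclidean topology for which $\Cr_n(\C)$ is a topological group. They also proved that $\Cr_n(\C)$ is not an ind-group, so the usual construction of a Lie algebra is not available.

The two obvious substitutes do not answer the second part. The tangent space of Demazure's functor \cite{Dem} contains all rational vector fields, whether or not they are tangent to a family. The vector fields whose flow is birational, studied by D.~Cerveau and J.~D\'eserti \cite{CD} and classified on surfaces by D.~Mar\'in and M.~Nicolau \cite{MN}, are closed neither under sums nor under brackets.

We will show that the vector fields of Mumford's problem do form a Lie algebra, and that they can be recognised from their poles alone. In the whole text, curves and hypersurfaces are irreducible.

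\begin{theorem}\label{ThmPlane}
For a rational vector field $D$ on $\p^2_\C$, the following are equivalent:
\begin{enumerate}
\item there is an analytic family $(f_t)$ in $\Cr_2(\C)$ with $f_0=\id$ and $\frac{d}{dt}f_t|_{t=0}=D$;
\item there is such a family that is algebraic and parametrised by $\A^1$;
\item $D$ is a finite sum of vector fields conjugate under $\Cr_2(\C)$ to $\partial/\partial x_1$;
\item each polar curve of $D$ is sent onto a line by some Cremona transformation;
\item each polar curve $C$ of $D$ satisfies $|K_Y+C|=|2K_Y+C|=\emptyset$, on a blow-up $Y$ of $\p^2$ on which $C$ is smooth.
\end{enumerate}
These vector fields form a simple Lie algebra, whose automorphism group is $\Cr_2(\C)$.
\end{theorem}

For instance, $P^{-1}\partial/\partial x_1$ is tangent to a family of Cremona transformations if $P=0$ is a rational curve of degree at most $5$. It is not if $P=0$ is a smooth cubic, or a rational sextic with ten nodes. The equivalence of $(4)$ and $(5)$ is the classical criterion of Coolidge, in the form given by Mohan Kumar and Murthy \cite{MKM}.\\

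In any dimension, the Lie algebra can be defined from the Euclidean topology. The \emph{tangent cone} $\lcr_n$ is the set of rational vector fields which are limits of $\lambda_j(f_j-\id)$, where $\lambda_j\in\C$ and $f_j$ tends to the identity in $\Cr_n(\C)$ (Definition~\ref{Def:Cone}).

A hypersurface of $\p^n$ is \emph{contractible} if some Cremona transformation contracts it. A divisor is \emph{homaloidal} if it is given by $h_0=0$, where $(h_0:\dots:h_n)$ is a Cremona transformation written without common factor. All components of such a divisor are contractible. We say that a hypersurface is \emph{almost contractible} if it is a component of a limit of homaloidal divisors of some fixed degree.

\begin{theorem}\label{ThmCone}
Let $n\ge 2$. For a rational vector field $D$ on $\p^n_\C$, the following are equivalent:
\begin{enumerate}
\item $D$ belongs to the tangent cone $\lcr_n$;
\item there are an analytic family $(f_t)$ in $\Cr_n(\C)$ and an integer $m\ge 1$ such that $f_t=\id+t^mD+O(t^{m+1})$;
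\item each polar hypersurface of $D$ is almost contractible.
\end{enumerate}
The family in $(2)$ can be chosen algebraic. The set $\lcr_n$ is the Lie algebra of derivations of a $\Cr_n(\C)$-invariant principal ideal domain in $\C(x_1,\dots,x_n)$. It is simple, and the adjoint action is an isomorphism $\Cr_n(\C)\to\Aut(\lcr_n)$.
\end{theorem}

No explicit set of generators of $\Cr_n(\C)$ is used in the proof. The following result shows that almost contractible hypersurfaces are very special. It is proved with the minimal model program, and gives the necessity of the conditions on the poles in Theorem~\ref{ThmPlane}.

\begin{theorem}\label{ThmPoles}
Let $H\subseteq\p^n_\C$ be an almost contractible hypersurface. Let $Y\to\p^n$ be a birational morphism from a smooth projective variety on which $H$ is smooth. Then $K_Y+H$ is not pseudo-effective.
\end{theorem}

By Theorem~\ref{ThmPlane}, the algebraic subgroups of $\Cr_2(\C)$ account for all of $\lcr_2$. This is a feature of the plane only.

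\begin{theorem}\label{ThmAlg}
Let $n\ge2$. The Lie algebra generated by the Lie algebras of all algebraic subgroups of $\Cr_n(\C)$ consists of the vector fields whose polar hypersurfaces are contractible. It is equal to $\lcr_n$ if and only if $n=2$.
\end{theorem}

The additional poles that we find for $n\ge 3$ come from conic bundles without rational sections. Degenerations of plane Cremona transformations were studied from another point of view in \cite{BC}. The behaviour in families of Cremona equivalence to a plane, for rational surfaces in $\p^3$, is studied in \cite{Mel}.

\section{Vector fields and contractible hypersurfaces}\label{Sec:Alg}

In this section, $\kk$ is any field of characteristic zero. We will need fields of functions of a parameter, and not only $\C$.

\subsection{Poles}
We put $K=\kk(x_1,\dots,x_n)$, where the $x_i$ are the coordinates of $\A^n\subseteq\p^n$, and identify $\Cr_n(\kk)$ with $\Aut_\kk(K)$. This group acts by conjugation on the Lie algebra
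$$\VF=\Der_\kk(K)=\textstyle\bigoplus_i K\partial_i,\qquad \partial_i=\partial/\partial x_i,$$
of rational vector fields. We write $\w\subseteq \VF$ for the subalgebra of polynomial vector fields. A \emph{coordinate system} is an $n$-tuple $(y_1,\dots,y_n)$ that generates $K$ over $\kk$, and its members are called \emph{coordinates}. The conjugates of $\partial_1$ are the corresponding fields $\partial/\partial y_1$.

A hypersurface $H\subseteq\p^n_\kk$ gives a valuation $v_H$ of $K$, with ring $\OO_H$. It is a \emph{polar hypersurface} of $D\in\VF$ if $D(\OO_H)\not\subseteq\OO_H$. We use the same letter for a prime divisor and for its strict transforms.

\begin{definition}
Let $\Sigma$ be a set of hypersurfaces containing the hyperplane at infinity. We denote by $R_\Sigma=\bigcap_{H\notin\Sigma}\OO_H$ the ring of functions with poles in $\Sigma$, which is a localisation of $\kk[x_1,\dots,x_n]$. The vector fields with poles in $\Sigma$ form the Lie algebra
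$$\VF_\Sigma=\textstyle\bigoplus_i R_\Sigma\,\partial_i=\Der_\kk(R_\Sigma).$$
We denote by $\cC$ the set of hypersurfaces contracted by some element of $\Cr_n(\kk)$, and by $\cN$ the set of valuations $v_H$ with $H\notin\cC$.
\end{definition}

A valuation belongs to $\cN$ if and only if all its images under $\Cr_n(\kk)$ are valuations of hypersurfaces. Hence $\cN$ is invariant under $\Cr_n(\kk)$.

\begin{lemma}\label{Lem:Vertical}
The following hold:
\begin{enumerate}
\item If $K=L(z)$, where $L\supseteq\kk$ is a field and $z$ is transcendental over $L$, then every $v\in\cN$ is trivial on $L$.
\item The hyperplanes, and the components of the homaloidal divisors, belong to~$\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(1)$ Suppose that $v(a)>0$ for some $a\in L^*$. Composing $v$ with the $L$-automorphisms $z\mapsto a^jz$, we get elements of $\cN$ which are pairwise distinct, since they differ at $z$. All are positive at $a$. This is impossible, as $a$ vanishes on finitely many hypersurfaces.

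$(2)$ The hyperplane $x_2=0$ belongs to $\cC$ by $(1)$, hence so does every hyperplane. If $f=(h_0:\dots:h_n)$ is written without common factor, a component of $h_0=0$ is either contracted by $f$ or sent onto a hyperplane.
\end{proof}

\subsection{Modules over the polynomial vector fields}
The next identity recovers multiplication by functions from brackets. Identities of this kind are a standard tool in the study of Lie algebras of derivations; see \cite{Gra,Jor,Sie}.

\begin{lemma}\label{Lem:Identity}
Let $\delta\in\VF$ and $y\in K$ be such that $\delta(y)=1$. For all $r\in K$ and $D\in\VF$,
\begin{equation}\label{Eq:Id}
[r\delta,[y^2\delta,D]]-2[ry\delta,[y\delta,D]]+[ry^2\delta,[\delta,D]]=-4rD(y)\,\delta.
\end{equation}
\end{lemma}

\begin{proof}
Write $a=D(y)$, $E'=[\delta,E]$ and $E_j=[y^j\delta,D]$. We use the rule $[p\delta,E]=pE'-E(p)\delta$. It gives $E_0=D'$, $E_1=yD'-a\delta$ and $E_2=y^2D'-2ya\delta$, whence
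$$E_2'-2yE_1'+y^2E_0'=-2a\delta,\qquad E_2(r)-2E_1(ry)+E_0(ry^2)=2ra.$$
A second use of the rule yields \eqref{Eq:Id}.
\end{proof}

\begin{lemma}\label{Lem:Module}
Let $B$ be a ring with $\kk[x_1,\dots,x_n]\subseteq B\subseteq K$. Let $V\subseteq\VF$ be a $\kk$-subspace such that $[b\partial_i,V]\subseteq V$ for all $b\in B$ and all $i$. Then $V=\bigoplus_iM\partial_i$, where $M\subseteq K$ is a $B$-module stable under $\partial_1,\dots,\partial_n$.
\end{lemma}

\begin{proof}
Put $M_i=\{a\in K\mid a\partial_i\in V\}$. By \eqref{Eq:Id}, we have $B\cdot D(x_i)\subseteq M_i$ for each $D\in V$. So the $M_i$ are $B$-modules and $V=\bigoplus M_i\partial_i$. For $i\ne j$, the equality $[x_i\partial_j,a\partial_i]=x_i\partial_j(a)\partial_i-a\partial_j$ gives $M_i\subseteq M_j$. Finally, $[\partial_j,a\partial_i]=\partial_j(a)\partial_i$.
\end{proof}

The following is a birational form of the decomposition of Anders\'en and Lempert~\cite{AL}.

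\begin{lemma}\label{Lem:Shears}
Every element of $\w$ is a finite sum of conjugates of $\partial_1$.
\end{lemma}

\begin{proof}
Let $a\in\kk(x_2,\dots,x_n)^*$ and $c\in\kk$. Replacing $x_1$ by $x_1/a$ or by $-1/(a(x_1+c))$, we see that $a\partial_1$ and $a(x_1+c)^2\partial_1$ are conjugate to $\partial_1$. So the finite sums of conjugates of $\partial_1$ form an invariant vector space that contains $a\partial_1$ and $ax_1\partial_1$.

For $d\ge1$, the homogeneous vector fields of degree $d$ form the sum of two non-isomorphic irreducible $\mathrm{GL}_n(\kk)$-modules, one of which is the kernel of the divergence. The field $x_2^d\partial_1$ lies in this kernel, and $x_1x_2^{d-1}\partial_1$ does not. Together they generate the whole module. The case $d=0$ is clear.
\end{proof}

\subsection{Invariant Lie algebras}

\begin{proposition}\label{Prop:Invariant}
Let $V\subseteq\VF$ be a Lie subalgebra that contains $\partial_1$ and is invariant under $\Cr_n(\kk)$. Then $V=\VF_\Sigma$ for a set $\Sigma\supseteq\cC$, and $R_\Sigma$ is a $\Cr_n(\kk)$-invariant principal ideal domain.
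\end{proposition}

\begin{proof}
We have $\w\subseteq V$ by Lemma~\ref{Lem:Shears}. By Lemma~\ref{Lem:Module}, $V=\bigoplus M\partial_i$, where $M$ is a module over the polynomial ring, contains $1$ and is stable under the $\partial_i$.

The ring $M'=\{a\in K\mid aV\subseteq V\}$ is contained in $M$. It is invariant under $\Cr_n(\kk)$ and contains $x_1$, so it contains all coordinates. Each $a\in\kk(x_2,\dots,x_n)^*$ is the product of the coordinates $ax_1$ and $1/x_1$. Hence $M'$ contains the principal ideal domain $B=\kk(x_2,\dots,x_n)[x_1]$, and $M$ is a $B$-module containing $B$.

Let $p$ be a prime of $B$ that divides the denominator of some element of $M$. B\'ezout's identity gives $p^{-1}\in M$. If $p^{-j}\in M$ with $j\ge1$, then $\partial_1(p)p^{-j-1}\in M$, and so $p^{-j-1}\in M$, because $\partial_1(p)$ is prime to $p$. By decomposition into partial fractions, $M$ is the ring obtained from $B$ by inverting all such primes $p$. In particular $M=M'$, and this ring is an invariant principal ideal domain. Being a localisation of the polynomial ring, it is equal to $R_\Sigma$, where $\Sigma=\{H\mid M\not\subseteq\OO_H\}$.

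Let $H\notin\Sigma$. As $M$ is invariant, each image of $v_H$ under $\Cr_n(\kk)$ is non-negative on $M$, hence on $B$. It is thus the valuation of a prime of $B$, which is the valuation of a hypersurface. This shows that $H\notin\cC$.
\end{proof}

\begin{corollary}\label{Cor:Generated}
The Lie algebra generated by the conjugates of $\partial_1$ is $\VF_\cC$.
\end{corollary}

\begin{proof}
It contains $\VF_\cC$ by Proposition~\ref{Prop:Invariant}. Conversely, $R_\cC$ is invariant because $\cN$ is. So $\VF_\cC=\Der_\kk(R_\cC)$ contains all conjugates of $\partial_1$.
\end{proof}

\subsection{Algebraic subgroups}

\begin{proposition}\label{Prop:AlgSub}
The Lie algebras of the algebraic subgroups of $\Cr_n(\C)$ generate the Lie algebra $\VF_\cC$.
\end{proposition}

\begin{proof}
Each conjugate of $\partial_1$ generates an additive subgroup. By Corollary~\ref{Cor:Generated}, it remains to see that the Lie algebra of an algebraic subgroup $G$ lies in $\VF_\cC$.

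The group $G$ is linear \cite[\S2.6]{BF}. By the Jordan decomposition, its Lie algebra is spanned by those of its subgroups isomorphic to $\mathbb G_a$ or $\mathbb G_m$, so we may assume that $G$ is one of these two groups. By Rosenlicht's theorems on quotients and cross-sections \cite{Ros}, we have $K=L(z)$ with $L=K^G$, and the Lie algebra of $G$ is spanned by the $L$-derivation $\partial/\partial z$ or $z\,\partial/\partial z$. By Lemma~\ref{Lem:Vertical}, the ring of any $v\in\cN$ is a local ring of $\p^1_L$. It is preserved by these two derivations.
\end{proof}

\section{The tangent cone, and the proof of Theorem~\ref{ThmCone}}

\subsection{Families and leading terms}

An \emph{analytic family} in $\Cr_n(\C)$ is given by $f_t=(h_0(t,\cdot):\dots:h_n(t,\cdot))$, where the $h_i$ are forms of the same degree whose coefficients are holomorphic near $t=0$, and where each $f_t$ is birational. It is \emph{algebraic} if the coefficients are algebraic functions of $t$. A morphism from a smooth curve to $\Cr_n(\C)$ is locally of this form \cite[\S2.3]{BF}. If $f_0=\id$, the functions $x_i\circ f_t$ have expansions in $K[[t]]$. We write $f_t=\id+t^mD+O(t^{m+1})$ if $x_i\circ f_t\equiv x_i+t^mD(x_i)$ modulo $t^{m+1}$ for each $i$.

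\begin{definition}\label{Def:Cone}
A rational vector field $D$ on $\p^n_\C$ belongs to the \emph{tangent cone} $\lcr_n$ if there are a sequence $(f_j)$ converging to the identity in the Euclidean topology of $\Cr_n(\C)$, complex numbers $\lambda_j$, and a non-empty Euclidean open set $\Omega\subseteq\C^n$, such that
$$\lim_{j\to\infty}\lambda_j(f_j(p)-p)=D(p)\quad\text{for each }p\in\Omega.$$
Here $f_j(p)$ is required to be a well-defined point of $\C^n$ for $j$ large.
\end{definition}

We first construct families over an arbitrary field $\kk$ of characteristic zero. Let $s$ be a new variable, and let $\Lambda\subseteq K(s)$ be the localisation of $K[s]$ at the ideal $(s)$.

\begin{lemma}\label{Lem:Leading}
For each $D\in\VF_\cC$, there are an integer $m\ge1$ and a $\kk(s)$-automorphism $\varphi$ of $K(s)$ such that
$$\varphi(a)\in a+s^mD(a)+s^{m+1}\Lambda\quad\text{for all }a\in K.$$
\end{lemma}

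\begin{proof}
Let $V$ be the set of $D\in \VF$ for which such a pair $(m,\varphi)$ exists. It contains each conjugate $\partial/\partial y_1$ of $\partial_1$, as we see from $y_1\mapsto y_1+s$. The automorphisms in question preserve $\Lambda$ and extend to $K[[s]]$. If $\varphi=\id+s^mD+\cdots$ and $\psi=\id+s^lE+\cdots$, then
$$\varphi\psi\varphi^{-1}\psi^{-1}=\id+s^{m+l}[D,E]+\cdots.$$
After replacing $s$ by $s^l$ in $\varphi$ and by $s^m$ in $\psi$, we get $\varphi\psi=\id+s^{ml}(D+E)+\cdots$. So $V$ is closed under brackets and sums. The set of conjugates of $\partial_1$ is stable under $\kk^*$, so $V$ contains the Lie algebra that they generate. This is $\VF_\cC$ by Corollary~\ref{Cor:Generated}.
\end{proof}

\subsection{Description of the tangent cone}
From now on the ground field is $\C$, unless we say otherwise. Let $\cA$ be the set of almost contractible hypersurfaces. It contains the hyperplanes.

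\begin{lemma}\label{Lem:Curve}
Let $H\in\cA$. There are a smooth affine curve $T$, a point $0\in T$ and a form $h$ with coefficients in $\OO(T)$, such that $h=0$ is a homaloidal divisor over the field $\C(T)$, and such that the form $h(0,\cdot)$ is non-zero and vanishes on $H$.
\end{lemma}

\begin{proof}
The Cremona transformations of degree exactly $d$ form an algebraic variety \cite[\S2.5]{BF}, and $(h_0:\dots:h_n)\mapsto\{h_0=0\}$ is a morphism from it to the projective space of divisors of degree $d$. For some $d$, the closure of the image contains a divisor having $H$ as a component. By the curve selection lemma, this divisor is the limit at $0$ along a morphism from a punctured smooth curve $T\setminus\{0\}$ to the variety of transformations of degree $d$. We then shrink $T$ and choose an equation.
\end{proof}

\begin{proposition}\label{Prop:Cone}
The three conditions of Theorem~$\ref{ThmCone}$ are equivalent, and the family in $(2)$ can be chosen algebraic. In particular, $\lcr_n=\VF_\cA$.
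\end{proposition}

\begin{proof}
$(2)\Rightarrow(1)$. An analytic family is continuous for the Euclidean topology. We take non-zero numbers $t_j\to0$, and put $\lambda_j=t_j^{-m}$.

$(1)\Rightarrow(3)$. A convergent sequence of $\Cr_n(\C)$ has bounded degree \cite[\S5.4]{BF}. Passing to a subsequence, we may assume that all $f_j$ have the same degree $d$. In affine coordinates we write $f_j=(h_{1,j}/h_{0,j},\dots,h_{n,j}/h_{0,j})$, with polynomials $h_{0,j},\dots,h_{n,j}$ of degree at most $d$ and without common factor. After rescaling and passing to a subsequence, $h_{0,j}$ converges to a polynomial $h_0\neq0$. Each component of $h_0=0$ belongs to $\cA$.

For each $i$, the polynomials $\lambda_j(h_{i,j}-x_ih_{0,j})$ have degree at most $d+1$ and converge pointwise on $\Omega$ to $h_0D(x_i)$. By interpolation, the limit is a polynomial. So $D\in\VF_\cA$.

$(3)\Rightarrow(2)$. Let $\OO$ be the ring of convergent power series in $t$ that are algebraic over $\C(t)$, and let $F$ be its field of fractions. The local ring of any smooth pointed curve embeds in $\OO$ by the choice of a local parameter. Let $\nu$ be the $t$-adic valuation of $F(x_1,\dots,x_n)$, whose residue field is $\C(x_1,\dots,x_n)$.

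Taking a product of forms given by Lemma~\ref{Lem:Curve}, we find $Q\in\OO[x_1,\dots,x_n]$ such that $Q_0=Q|_{t=0}$ is non-zero and $Q_0D$ is a polynomial vector field. By Lemma~\ref{Lem:Vertical}, all components of $Q=0$ are contractible over $F$. We can thus apply Lemma~\ref{Lem:Leading}, over the field $\kk=F$, to the vector field $\widehat D=(Q_0/Q)D$. We obtain an automorphism
$$x_i\mapsto x_i+s^m\widehat D(x_i)+s^{m+1}\frac{a_i(s)}{b_i(s)},\qquad a_i,b_i\in F(x_1,\dots,x_n)[s],\quad b_i(0)\ne0.$$
It specialises to an element of $\Cr_n(F)$ for all but finitely many values of $s$ in $F$. We take $s=t^N$ with $N$ large. Then $\nu(b_i(t^N))=\nu(b_i(0))$, and $\nu(a_i(t^N))$ is bounded below independently of $N$. So the last term has valuation greater than $Nm$. As $\nu(\widehat D(x_i)-D(x_i))>0$, we get $\psi\in\Cr_n(F)$ such that
$$\nu\big(\psi(x_i)-x_i-t^{Nm}D(x_i)\big)>Nm\quad\text{for each }i.$$
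Write $\psi(x_i)=h_i/h_0$ with polynomials $h_i$, where $\nu(h_0)=0$. All the $h_i$ then have coefficients in $\OO$. They define the identity for $t=0$, and a birational map for each small $t\ne0$. This is an algebraic family with $f_t=\id+t^{Nm}D+O(t^{Nm+1})$.
\end{proof}

\subsection{Ideals and automorphisms}
We follow here the method used in \cite{Gra,Jor,Sie} for vector fields on manifolds and affine varieties. The ring $R_\cA$ has no $\C$-points, so we apply the method to the subalgebra $\w$, and then use \eqref{Eq:Id}. In this subsection, $\Sigma$ is any set of hypersurfaces containing the hyperplane at infinity.

\begin{lemma}\label{Lem:Simple}
The Lie algebra $\VF_\Sigma$ is simple.
\end{lemma}

\begin{proof}
By Lemma~\ref{Lem:Module}, an ideal has the form $\bigoplus I\partial_i$, where $I$ is an ideal of $R_\Sigma$ stable under the $\partial_i$. If $I\neq0$, it contains a non-zero polynomial, and hence $1$.
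\end{proof}

\begin{lemma}\label{Lem:Isotropy}
A proper Lie subalgebra $\h\subsetneq\w$ of codimension at most $n$ is the algebra of all polynomial vector fields vanishing at some point $q\in\C^n$.
\end{lemma}

\begin{proof}
Let $\h_1$ be the kernel of the action of $\h$ on $\w/\h$, and $\h_2$ the kernel of the action of $\h_1$ on $\w/\h_1$. Both have finite codimension, and $[\w,[\w,\h_2]]\subseteq\h$. By \eqref{Eq:Id}, the ideal
$$I=\{a\in\C[x_1,\dots,x_n]\mid a\w\subseteq\h\}$$
contains every $a$ such that $a\partial_1,\dots,a\partial_n\in\h_2$. It is thus a proper ideal of finite codimension. It is stable under $\h$, since $D(a)E=[D,aE]-a[D,E]$. In characteristic zero, a derivation that preserves an ideal preserves its minimal primes. So all elements of $\h$ vanish at a zero $q$ of $I$, and we conclude by comparing codimensions.
\end{proof}

\begin{proposition}\label{Prop:Aut}
Every automorphism $\Phi$ of the complex Lie algebra $\VF_\Sigma$ is the conjugation by a unique element of $\Cr_n(\C)$.
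\end{proposition}

\begin{proof}
The dimension of $\w$ is countable. Hence there is a Zariski-dense set $Z\subseteq\C^n$ at whose points all elements of $\Phi(\w)$ are regular and $\Phi(\partial_1)$ does not vanish. For $p\in Z$, Lemma~\ref{Lem:Isotropy} applies to $\{D\in\w\mid\Phi(D)(p)=0\}$, and gives a point $q(p)$ such that
$$\Phi(rD)(p)=r(q(p))\,\Phi(D)(p)\qquad(r\in\C[x_1,\dots,x_n],\ D\in\w).$$
Taking $D=\partial_1$, we see that $p\mapsto r(q(p))$ is the restriction of a rational function $\sigma(r)$. The map $\sigma$ is a homomorphism of $\C$-algebras, and $\Phi(rD)=\sigma(r)\Phi(D)$ for $r$ and $D$ as above.

Put $y_i=\sigma(x_i)$ and $\delta_i=\Phi(\partial_i)$. The $\delta_i$ commute. Applying $\Phi$ to $[\partial_i,x_j\partial_1]$, we find $\delta_i(y_i)=1$, and $\delta_i(y_j)=0$ for $j\neq i$. So the $y_i$ are algebraically independent, $\sigma$ extends to an embedding $K\to K$, and the $\delta_i$ form a $K$-basis of $\VF$.

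Let $D\in\VF_\Sigma$, and choose a polynomial $r\ne0$ with $rD\in\w$. We apply $\Phi$ to the identity \eqref{Eq:Id} for $(\partial_i,x_i,r,D)$, and compare it with the identity for $(\delta_i,y_i,\sigma(r),\Phi(D))$. This gives $\sigma(r)\,\Phi(D)(y_i)=\sigma(rD(x_i))$, that is,
$$\Phi(D)=\textstyle\sum_i\sigma(D(x_i))\,\delta_i.$$
For $a\in R_\Sigma$, the field $a\delta_1$ lies in $\VF_\Sigma=\Phi(\VF_\Sigma)$, so $a\in\sigma(K)$. Hence $\sigma$ is an automorphism of $K$, and $\Phi(D)=\sigma D\sigma^{-1}$. It is unique, because $\Phi(x_i\partial_1)=\sigma(x_i)\Phi(\partial_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{ThmCone}$]
By Proposition~\ref{Prop:Cone}, $\lcr_n=\Der(R_\cA)$ is a Lie algebra. Condition $(2)$ shows that it is invariant under conjugation. By Proposition~\ref{Prop:Invariant}, we have $\cC\subseteq\cA$, and $R_\cA$ is an invariant principal ideal domain. The remaining assertions follow from Lemma~\ref{Lem:Simple} and Proposition~\ref{Prop:Aut}.
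\end{proof}

\section{An obstruction to being a pole}

In this section we prove Theorem~\ref{ThmPoles}. We run a minimal model program on a one-parameter family and follow it on the special fibre, as is done for the deformation invariance of log plurigenera in \cite{dFH,HMX}. In our case the limit divisor can be reducible, non-reduced and arbitrarily singular, so we will control the program only at the generic points of two divisors of the special fibre. We use the terminology of \cite{KM}.

Let $H$ and $Y$ be as in the theorem. We assume, for contradiction, that $K_Y+H$ is pseudo-effective.

\subsection{Choice of a boundary}\label{SubSec:Boundary}
Take $(T,0)$ and $h$ as in Lemma~\ref{Lem:Curve}, and choose a component of $\{h=0\}\subseteq\p^n\times T$ that contains $H\times\{0\}$. It dominates $T$. By Lemma~\ref{Lem:Vertical}, its generic fibre is contracted by some $\gamma\in\Cr_n(\C(T))$. Let $\cH$ be its strict transform in $Y\times T$. Put $S=Y\times\{0\}$, and let $m\ge1$ be the multiplicity of $H$ in $\cH|_S$.

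Fix a projective log resolution $\mu\colon\cW\to Y\times T$ of $S+\cH$, such that $\gamma$ induces a morphism from the generic fibre of $\cW\to T$ to $\p^n_{\C(T)}$. The preimages $\ell$ of general lines sweep out a dense subset of the geometric generic fibre, and satisfy
\begin{equation}\label{Eq:Lines}
K_\cW\cdot\ell=-(n+1),\qquad\cH\cdot\ell=0.
\end{equation}

Choose an ample $\Q$-divisor $\alpha$ on $Y$, so small that $K_Y+\alpha$ is not pseudo-effective and that the pull-back of $\alpha$ has degree less than $n+1$ on $\ell$. Let $\tau$ be the smallest real number such that $K_Y+\alpha+\tau H$ is pseudo-effective. Since $K_Y+\alpha+H$ is big, we have $0<\tau<1$.

Take effective $\R$-divisors $G_j$ whose classes converge to that of $K_Y+\alpha+\tau H$. By minimality of $\tau$, the coefficient of $H$ in $G_j$ tends to zero. We may thus remove it, and assume that no $G_j$ contains $H$.

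Choose an integer $N$ such that $N\alpha$ is very ample and $\tau+1/N\le1$. Let $A\in|N\alpha|$ be very general. Then:
\begin{enumerate}
\item[(a)] $A$ is smooth, irreducible and transverse to $H$, so $(Y,\frac1NA+\tau H)$ is canonical;
\item[(b)] $A$ is not a component of $\cH|_S$, nor of any $G_j$;
\item[(c)] $\mu$ is an isomorphism over the generic point of $A\times\{0\}$, and $\mu^*(A\times T)$ is smooth and has simple normal crossings with $S$, $\cH$ and the exceptional divisors.
\end{enumerate}

\begin{lemma}\label{Lem:NoCurve}
Let $X$ be a normal projective variety, with a birational map $Y\dasharrow X$ that is an isomorphism at the generic points of $H$ and $A$. Let $\Theta$ be an effective $\R$-divisor on $X$, with coefficients $\tau$ along $H$ and $1/N$ along $A$, such that $K_X+\Theta$ is $\R$-Cartier. Let $g\colon X\to Z$ be a morphism for which $-(K_X+\Theta)$ is relatively ample. Then no curve contracted by $g$ passes through a general point of $H$ or of $A$.
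\end{lemma}

\begin{proof}
Call a Weil $\R$-divisor \emph{good} if it is $\R$-linearly equivalent to an effective divisor that contains neither $H$ nor $A$. Let $p\colon V\to X$ and $q\colon V\to Y$ be a common projective resolution. Put $\Xi=K_V+\Theta_V$, where $\Theta_V$ is the strict transform of $\Theta$. By (a), we have
$$\Xi=q^*\big(K_Y+\tfrac1NA+\tau H\big)+E,$$
where $E$ is effective and contains neither $H$ nor $A$. The class of $\Xi$ is thus the limit of the classes of the good divisors $q^*G_j+E$. Fix an ample divisor $L_V$ on $V$. For each $\varepsilon>0$, the divisor $\Xi+\varepsilon L_V-(q^*G_j+E)$ is ample when $j$ is large, so $\Xi+\varepsilon L_V$ is good. Its push-forward $K_X+\Theta+\varepsilon p_*L_V$ is good too.

Choose an ample Cartier divisor $L$ on $X$ such that the sheaf $\OO_X(L-p_*L_V)$ is globally generated. Then $L-p_*L_V$ is good, and hence so is $K_X+\Theta+\varepsilon L$. For small $\varepsilon$, this last divisor is negative on all curves contracted by $g$. These curves therefore lie in the support of an effective divisor that contains neither $H$ nor $A$.
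\end{proof}

\subsection{The proof of Theorem~\ref{ThmPoles}}
Let $\eta$ and $\eta'$ be the generic points of $H\times\{0\}$ and $A\times\{0\}$ in $Y\times T$, and put $c=\tau/m$. Near $\eta$ we have $c\cH|_S=\tau H$, with $\tau<1$. By inversion of adjunction \cite[Theorem 5.50]{KM}, the pair $(Y\times T,S+c\cH)$ is plt near $\eta$.

Let $E_1,\dots,E_r$ be the $\mu$-exceptional divisors lying over $0\in T$. An exceptional divisor whose image contains $\eta$ has image $H\times\{0\}$. It is thus one of the $E_i$, and its discrepancy $a_i$ for the above pair is greater than $-1$. Choose $b\in(0,1)$ such that $a_i+b>0$ for all these divisors, and define on $\cW$ the boundary
$$\Delta=S+c\cH+\tfrac1N\mu^*(A\times T)+b(E_1+\dots+E_r).$$
The pair $(\cW,\Delta)$ is plt by (c). Subtracting from $\Delta$ a small multiple of the fibre over $0$ gives a klt boundary with the same numerical class over $T$, so the results of \cite{BCHM} apply to $(\cW,\Delta)$. By \eqref{Eq:Lines} and the choice of $\alpha$, we have $(K_\cW+\Delta)\cdot\ell<0$. Hence $K_\cW+\Delta$ is not pseudo-effective over $T$.

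We first run a $(K_\cW+\Delta)$-minimal model program with scaling over $Y\times T$. As $\mu$ is birational, it ends with a relative minimal model $(\cX_0,\Delta_0)$ \cite[Corollary 1.4.2]{BCHM}. Over a neighbourhood of $\eta$, the relatively nef divisor $K_{\cX_0}+\Delta_0$ is relatively numerically equivalent to $\sum(a_i+b)E_i$, where the sum is over the remaining exceptional divisors. By the negativity lemma \cite[Lemma 3.39]{KM}, there are none. Since $Y\times T$ is smooth, $\cX_0\to Y\times T$ is an isomorphism over $\eta$. It is an isomorphism over $\eta'$ by (c).

The divisor $K_{\cX_0}+\Delta_0$ is still not pseudo-effective over $T$. By \cite[Corollary 1.3.3]{BCHM}, there is a sequence of divisorial contractions and flips over $T$,
$$(\cX_0,\Delta_0)\dasharrow(\cX_1,\Delta_1)\dasharrow\dots\dasharrow(\cX_e,\Delta_e),$$
which ends with a Mori fibre space. All these pairs are plt. For $0\le i\le e$, let $f_i\colon\cX_i\to\mathcal Z_i$ be the extremal contraction at step $i$. In particular, $f_e$ is of fibre type.

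Suppose that $Y\times T\dasharrow\cX_i$ is an isomorphism at $\eta$ and $\eta'$, as it is for $i=0$. The strict transform $S_i$ of $S$ is then a divisor, and it is normal because the pair is plt. By adjunction,
$$(K_{\cX_i}+\Delta_i)|_{S_i}=K_{S_i}+\Theta$$
with $\Theta$ effective. The coefficients of $H$ and $A$ in $\Theta$ can be computed on $Y\times T$, and are $cm=\tau$ and $1/N$. By Lemma~\ref{Lem:NoCurve}, no curve of $S_i$ contracted by $f_i$ passes through a general point of $H$ or $A$.

Any curve of $\cX_i$ that is contracted by $f_i$ and passes through such a point lies in the fibre over $0$. Near that point, this fibre is equal to $S_i$. So there is no such curve at all. As $f_i$ has connected fibres and a normal target, it is birational, and is an isomorphism at $\eta$ and $\eta'$. Hence $i<e$, and $Y\times T\dasharrow\cX_{i+1}$ is again an isomorphism at $\eta$ and $\eta'$. By induction we reach $i=e$, which is a contradiction. \qed

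\section{The Lie algebra of the plane Cremona group}

In this section $n=2$. We denote by $\mathfrak s$ the vector space of finite sums of conjugates of $\partial_1$. We will see that no brackets are needed in Corollary~\ref{Cor:Generated}. This is what allows us to use first derivatives in Theorem~\ref{ThmPlane}.

\begin{lemma}\label{Lem:Pencil}
For each coordinate system $(u,w)$, the derivations of the $\C$-algebra $\C(u)[w]$ belong to $\mathfrak s$.
\end{lemma}

\begin{proof}
For $c\in\C$, put $u_c=1/(u-c)$. We have $\C(u)[w]=\C[u,w]+\sum_c\C[u_c,w]$ and $\partial/\partial u=-u_c^2\,\partial/\partial u_c$. So a derivation of $\C(u)[w]$ is a finite sum of vector fields, each polynomial in some coordinate system. We conclude by Lemma~\ref{Lem:Shears}.
\end{proof}

\begin{proposition}\label{Prop:Sums}
If each polar curve of $D$ is sent onto a line by some Cremona transformation, then $D\in\mathfrak s$.
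\end{proposition}

\begin{proof}
A \emph{chain} is a sequence $u_0=x_1,u_1,\dots,u_m$ in which any two consecutive terms form a coordinate system. By the Noether--Castelnuovo theorem, $\Cr_2(\C)$ is generated by the affine maps, $(1/x_1,x_2/x_1)$ and $(1/x_1,1/x_2)$. It is thus generated by the exchange of $x_1$ and $x_2$ and the maps that fix $x_1$. Consequently, every coordinate is the last term of a chain.

The \emph{height} of a curve $C\subseteq\p^2$ is the least $m$ for which there is a chain such that $v_C$ is non-trivial on $\C(u_m)$. It is finite if $C$ can be sent onto a line. We prove that $D\in\mathfrak s$ whenever all its polar curves have finite height. We argue by induction on their maximal height $m$, and on the number of those of height $m$.

The curves of height $0$ are the lines $x_1=c$ and the line at infinity. If $D$ has no other poles, it preserves $\C(x_1)[x_2]$, and Lemma~\ref{Lem:Pencil} applies.

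Let $C$ be a polar curve of height $m\ge1$. Take a corresponding chain, and put $u=u_{m-1}$ and $w=u_m$. The valuation $v_C$ is trivial on $\C(u)$, but not on $\C(w)$. After a homography in $w$, we have $v_C(w)<0$, so $\OO_C$ is the localisation of $\C(u)[1/w]$ at $1/w$. Write
$$D=a\,\partial/\partial u+b\,\partial/\partial w,\qquad a,b\in\C(u)(w).$$
Let $D_1$ be obtained by replacing $a$ and $b$ by their polynomial parts in $w$. Then $D_1\in\mathfrak s$ by Lemma~\ref{Lem:Pencil}, and $D-D_1$ has no pole along $C$.

If $C'\ne C$ is a curve whose valuation is trivial on $\C(u)$, then $\OO_{C'}$ is a localisation of $\C(u)[w]$, so $C'$ is not a pole of $D_1$. Hence all polar curves of $D_1$ other than $C$ have height less than $m$. The induction hypothesis applies to $D-D_1$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{ThmPlane}$]
If $D=D_1+\dots+D_r$ as in $(3)$, then $t\mapsto\exp(tD_1)\circ\dots\circ\exp(tD_r)$ is a morphism $\A^1\to\Cr_2(\C)$ with derivative $D$ at $0$. So $(3)\Rightarrow(2)\Rightarrow(1)$, and $(1)$ implies that $D\in\lcr_2$.

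Let $C$ be a polar curve of an element of $\lcr_2$. By Theorems~\ref{ThmCone} and~\ref{ThmPoles}, $K_Y+C$ is not pseudo-effective. Neither $K_Y+C$ nor $2K_Y+C$ can then be linearly equivalent to an effective divisor, which is $(5)$.

Assume $(5)$. The condition $|K_Y+C|=\emptyset$ means that $C$ is rational. A smooth rational curve on a smooth rational surface with $|2K_Y+C|=\emptyset$ is sent onto a line by a birational map $Y\dasharrow\p^2$ \cite[\S2]{MKM}. This gives $(4)$. Finally, $(4)\Rightarrow(3)$ is Proposition~\ref{Prop:Sums}.

The five conditions are thus equivalent to $D\in\lcr_2$, and the last assertion follows from Theorem~\ref{ThmCone}.
\end{proof}

The proof shows that $\cA=\cC$ in the plane. We also obtain the jets of all orders.

\begin{corollary}
Let $\varphi$ be an automorphism of the $\C[t]$-algebra $K[t]/(t^{m+1})$ that is the identity modulo $t$. It is the $m$-jet of an analytic family in $\Cr_2(\C)$ if and only if it preserves $R_\cC[t]/(t^{m+1})$. In this case, it is the $m$-jet of a morphism $\A^1\to\Cr_2(\C)$.
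\end{corollary}

\begin{proof}
Write a family as $(h_0:h_1:h_2)$, without common factor over the ring of convergent series. Then $h_0(t,\cdot)=0$ is homaloidal for small $t\ne0$, so the components of $h_0(0,\cdot)=0$ lie in $\cA=\cC$. All Taylor coefficients of $x_i\circ f_t$ thus lie in $R_\cC$. As $R_\cC$ is a localisation of $\C[x_1,x_2]$, the jet preserves $R_\cC[t]/(t^{m+1})$.

Conversely, suppose that $\varphi$ preserves this ring and that $\varphi\equiv\id+t^jD$ modulo $t^{j+1}$. Then $D\in\Der(R_\cC)$. Let $(f_t)$ be a family given by Theorem~\ref{ThmPlane}(2). Composing $\varphi$ with the inverse of the jet of $f_{t^j}$ increases $j$, and we conclude by induction.
\end{proof}

\section{Conic bundles, and the proof of Theorem~\ref{ThmAlg}}

The first assertion of Theorem~\ref{ThmAlg} is Proposition~\ref{Prop:AlgSub}, and the equality for $n=2$ follows from Theorem~\ref{ThmPlane}. It remains to find, for each $n\ge3$, a hypersurface in $\cA\setminus\cC$.

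\begin{lemma}\label{Lem:Conic}
Suppose that $K$ is the function field of a smooth conic over a subfield $L\supseteq\C$. Every hypersurface $H$ such that $v_H$ is non-trivial on $L$ is almost contractible.
\end{lemma}

\begin{proof}
Write $K=L(u,w)$, where $u^2-aw^2=b$ and $a,b\in L^*$. For $e\in L$, the substitution
$$u\mapsto\frac{(1+ae^2t^2)u+2aet\,w}{1-ae^2t^2},\qquad w\mapsto\frac{2et\,u+(1+ae^2t^2)w}{1-ae^2t^2}$$
preserves $u^2-aw^2$, and its inverse is obtained by changing $t$ into $-t$. It defines an algebraic family of Cremona transformations through the identity. The derivative at $0$ is $2e\delta$, where $\delta$ is the $L$-derivation with $\delta(u)=aw$ and $\delta(w)=u$. So $L\delta\subseteq\lcr_n$. If $v_H(e)$ is negative enough, $e\delta$ has a pole along $H$, and we apply Theorem~\ref{ThmCone}.
\end{proof}

\subsection{Dimension at least four}

\begin{proposition}\label{Prop:Four}
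For $n\ge4$, there is an almost contractible hypersurface of $\p^n$ that is not ruled, and hence not contractible.
\end{proposition}

\begin{proof}
Take coordinates $u,w,y_1,\dots,y_{n-2}$ on $\A^n$, put $y_{n-1}=u^2-y_1w^2$, and let $\pi=(y_1,\dots,y_{n-1})\colon\A^n\to\A^{n-1}$. Let $Z\subseteq\A^{n-1}$ be a general hypersurface of degree greater than $n$. It is not uniruled. The component $H$ of $\pi^{-1}(Z)$ that dominates $Z$ is almost contractible, by Lemma~\ref{Lem:Conic}.

Since $\dim Z\ge2$, there is a point of $Z$ at which $y_1,y_{n-1}$ are part of a regular system of parameters. The quaternion algebra $(y_1,y_{n-1})$ over $\C(Z)$ thus has a non-trivial residue along $y_{n-1}=0$. So the generic fibre of $H\to Z$ is a conic without rational point.

Suppose that $H$ is birational to $H'\times\p^1$. As $Z$ is not uniruled, the map $H\to Z$ factors rationally through $H'$. The extension $\C(H')/\C(Z)$ is then algebraic. It is trivial, because $\C(Z)$ is algebraically closed in $\C(H)$. The conic would thus be rational, a contradiction. Finally, a divisor contracted by a birational map to a smooth projective variety is ruled, by a theorem of Abhyankar \cite[VI.1.2]{Kol}.
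\end{proof}

\subsection{Dimension three}
A conic bundle over a curve is ruled, so we need a finer invariant. We adapt the method of Clemens and Griffiths \cite{CG} to a threefold with a surface in it.

\begin{example}\label{TheExample}
Let $Q_0,Q_1,Q_2$ be general quadratic forms on $\p^2$, and let $X$ be the smooth double cover of $\p^1\times\p^2$ given by
$$z^2=Q_0s_0^2+2Q_1s_0s_1+Q_2s_1^2.$$
It is a quadric fibration over $\p^1$, and is thus rational by Tsen's theorem. The projection $\pi\colon X\to\p^2$ is a conic bundle, whose discriminant is the smooth quartic $C=\{Q_1^2=Q_0Q_2\}$. The components of the singular fibres are parametrised by
$$\Gamma=\{Q_0=r_0^2,\ Q_1=r_0r_1,\ Q_2=r_1^2\}\subseteq\p^4.$$
This is a connected \'etale double cover of $C$, of genus $5$. The intermediate Jacobian $J(X)$ is the Prym variety of $\Gamma\to C$ \cite{Bea}, which has dimension $2$.

Let $Y\to X$ be the blow-up of the curve formed by the nodes of the singular fibres, which is isomorphic to $C$. Then $J(Y)=J(X)\times J(C)$. The strict transform $H\subseteq Y$ of $\pi^{-1}(C)$ is a $\p^1$-bundle over $\Gamma$. As $\pi^{-1}(C)$ has multiplicity two along the blown-up curve, $H$ has degree $-2$ on the fibres of this bundle.
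\end{example}

\begin{proposition}\label{Prop:Three}
No birational map $Y\dasharrow\p^3$ contracts $H$.
\end{proposition}

\begin{proof}
We use rational cohomology. The Gysin map $H^1(\Gamma)=H^1(H)\to H^3(Y)$ is non-zero. Indeed, following it by restriction to $H$ and integration along the fibres of $H\to\Gamma$ gives multiplication by $-2$.

Suppose that some birational map $Y\dasharrow\p^3$ contracts $H$. By Hironaka's theorem, its inverse becomes a morphism $q\colon W\to Y$ after a sequence of blow-ups
$$W=W_r\to\dots\to W_1\to W_0=\p^3.$$
Here the centre $C_i\subseteq W_{i-1}$ is a point or a smooth curve, and has normal crossings with the previous exceptional divisors. Write $E_i\subseteq W_i$ for the exceptional divisor of the $i$-th blow-up. For some $j$, the surface $H$ is the strict transform of $E_j$, and then $C_j\simeq\Gamma$. For $i\ge j$, the strict transform $H_i\subseteq W_i$ of $E_j$ is smooth, maps to $\Gamma$, and satisfies $H^1(H_i)=H^1(\Gamma)$.

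We have $H^3(W)=\bigoplus H^1(C_i)$, and $J(W)=\prod J(C_i)$ as principally polarised abelian varieties. The map $q^*$ identifies $J(Y)$ with a polarised direct factor of $J(W)$, and $q_*$ is the projection onto it. The decomposition into indecomposable factors is unique \cite[\S3]{CG}, so $J(Y)$ is the product of some of the $J(C_i)$. These have dimension at most $3$, because $J(Y)=J(X)\times J(C)$. It follows that, for some curve $C_i$ of genus at most $3$, the Gysin map of $H_r\subseteq W$ has a non-zero component
$$\gamma_i\colon H^1(\Gamma)\to H^1(C_i).$$
Up to sign, the projection $H^3(W)\to H^1(C_i)$ consists of pushing forward to $W_i$, restricting to $E_i$ and integrating along the fibres of $E_i\to C_i$.

We have $i\ne j$, since $\Gamma$ has genus $5$. If $i<j$, the image of $H_r$ in $W_i$ has dimension at most $1$, so $\gamma_i=0$. If $i>j$, the surfaces $H_i$ and $E_i$ meet transversally, and $\gamma_i$ factors through the pull-back $H^1(\Gamma)\to H^1(H_i\cap E_i)$. The intersection $H_i\cap E_i$ is a section of $E_i\to C_i$ if $C_i\subseteq H_{i-1}$, and is a union of fibres otherwise. Its components have genus at most $3$, so their maps to $\Gamma$ are constant. Again $\gamma_i=0$, which is a contradiction.
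\end{proof}

Identify $Y$ birationally with $\p^3$. By Proposition~\ref{Prop:Three}, $H$ becomes a surface of $\p^3$ that is not contractible. It is almost contractible by Lemma~\ref{Lem:Conic}, applied to the conic bundle $\pi$. Together with Proposition~\ref{Prop:Four}, this completes the proof of Theorem~\ref{ThmAlg}.

\begin{remark}
For $n\ge3$, the subalgebra $\VF_\cC\subsetneq\lcr_n$ is invariant under $\Cr_n(\C)$. The adjoint representation is thus reducible, although $\lcr_n$ is simple.
\end{remark}

\begin{remark}
Two features of Theorem~\ref{ThmPlane} are left undecided for $n\ge3$. We do not know whether one can always take $m=1$ in Theorem~\ref{ThmCone}, nor whether the converse of Theorem~\ref{ThmPoles} holds. A first test case for the latter question is a smooth quartic threefold in $\p^4$.
\end{remark}

\end{document}
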